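\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\Lin}{\mathcal L}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathrm E}
\newcommand{\fr}{\mathrm f}
\newcommand{\ra}{\mathrm r}

\begin{document}
\title{Exact Nonparametric Testing of Random Utility Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives a test of Random Utility Models that controls size in every finite sample. It uses the statistic of Kitamura and Stoye (2018) and needs only the generators of the cone of rationalizable choice probabilities. It restricts neither the dimension, nor the cone, nor the weighting matrix, nor the true probabilities. At nondegenerate boundary points its rejection probability is within $O(N^{-1/2})$ of the nominal level. We also show that, in every dimension, an exact test can match an oracle that knows the distribution of the sampling error, up to $o(N^{-1/2})$ in the critical value. A new critical value is needed even in fixed dimension: the validity theorem for cone tightening is false as stated, and with two goods and identity weighting its limiting rejection probability under the null can be arbitrarily close to one.
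\end{abstract}
\maketitle

\section{Introduction}

This paper studies how to test whether cross-sections of demand come from a population of utility maximizers. Kitamura and Stoye (2018; KS henceforth) reduce the question to whether a vector $\pi$ of $I$ choice probabilities lies in a cone $\C=\{A\nu:\nu\ge0\}$. They measure the distance from the sample frequencies to $\C$ and simulate a critical value from a tightened cone. Their main statistical result, Theorem 4.2, asserts that this test has correct asymptotic size. It takes $A$ as fixed, requires a diagonal weighting matrix, and imposes a moment condition on $\pi$. We obtain a finite sample version of its conclusion without any of these restrictions, for the same statistic and a new critical value. There are three contributions.

First, the critical value has to change. We characterize the strictly positive boundary points at which cone tightening is asymptotically valid. The condition can fail in the three-budget example of KS. With more budgets, two goods and identity weighting, the limiting probability of rejecting a fixed rational population can be arbitrarily close to one.

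Next, we construct a critical value that is \emph{exact}, meaning that the null rejection probability is at most $\alpha$ at every sample size. Each replication requires one convex program in the variables of KS and one additional scalar. There is no maximization over nuisance parameters and no Bonferroni correction. At nondegenerate boundary points the rejection probability is $\alpha-O(N^{-1/2})$, and local power equals that of the test based on the same statistic with the binding constraints known.

Finally, we let the dimension grow. The test is consistent at rate $N^{-1/2}$ whatever the dimension. If $I=o(N)$, its critical value exceeds that of an oracle by at most $o(N^{-1/2})$. A second, less explicit construction achieves this with no restriction on $I$.

Section 2 reviews earlier work. Section 3 analyzes cone tightening, Section 4 presents the exact test, Section 5 treats growing dimension, and Section 6 concludes. All proofs are in Appendix A.

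\section{Related Literature}

The population problem goes back to McFadden and Richter (1991), and we use its reduction by KS unchanged. Fang, Santos, Shaikh, and Torgovitsky (2023) test $\pi\in\C$ for general $A$. Their guarantee is asymptotic. In the arXiv version it requires $I^2/N\to0$ up to logarithms, together with an anti-concentration condition. They note that the argument of KS relies on an acuteness property of the columns of $A$, which holds in demand problems. Section 3 shows that this property is not sufficient. Bai et al.\ (2026) allow for estimated $A$ and rapidly growing dimension, again asymptotically, by choosing a direction on one subsample and testing it on another. The tests of Cox and Shi (2023) are exact in normal models with known covariance.

The closest antecedent of our treatment of slack constraints is Fang and Seo (2021); see also Hong and Li (2018). Fang and Seo observe that shrinking a null parameter toward the apex of a convex cone can only increase the distance statistic. They use this to obtain asymptotic validity under strong approximation and anti-concentration assumptions. We use their inequality.

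Exact tests of composite hypotheses can be obtained by maximizing a p-value over the nuisance parameter (Berger and Boos, 1994; Dufour, 2006). Here that is a nonconvex problem over $\C$. Li and Henry (2022) give finite sample inference for incomplete parametric models. Romano and Wolf (2000) and Derumigny, Girard, and Guyonvarch (2025) combine finite sample validity with asymptotic exactness for scalar parameters. Our coupling is a version of the dyadic construction of Koml\'os, Major, and Tusn\'ady (1975). We know of no earlier test of $\pi\in\C$ with the combination of properties established below, and of no earlier report that cone tightening can fail.

\section{Analysis of Cone Tightening}

\subsection{Setting up the Model}
There are $J$ budgets. The other budget planes cut budget $j$ into $I_j$ \emph{patches}, and $I=\sum_jI_j$. As in KS, we drop intersections of budget planes in the examples. A \emph{probability vector} $\pi=(\pi_1',\dots,\pi_J')'$ stacks one distribution over patches for each budget. The $H$ columns of $A$ are the binary probability vectors that satisfy the Strong Axiom of Revealed Preference; we call them \emph{types}. By Theorem 3.1 of KS, $\pi$ is rationalizable if and only if $\pi\in\C=\{A\nu:\nu\geq0\}$.

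Throughout, we observe independent random samples of sizes $N_1,\dots,N_J$ from $\pi_1,\dots,\pi_J$. Let $\hat\pi$ be the vector of sample frequencies and $N=\sum_jN_j$. Fix a positive definite $\Omega$ with largest eigenvalue $\omega$. Write $\langle x,y\rangle=x'\Omega y$, with norm $\|\cdot\|$ and projections $\Pi$, and write $|\cdot|$ for the Euclidean norm. Put
\[
d(x)=\min_{\eta\in\C}\|x-\eta\|,\qquad D=d(\hat\pi).
\]
The statistic of KS is $\mathcal J_N=ND^2$. The following assumption is used only for limits.

\begin{ass}\label{ass}
$J$ is fixed and $N_j/N\to\rho_j>0$ for every $j$.
\end{ass}

Under it, and for fixed $\pi$, $\sqrt N(\hat\pi-\pi)$ converges in law to a vector $\zeta\sim N(0,\Sigma)$.

Let $\bar a=A\mathbf 1_H/H$ be the average type, and let $\tau_N\to0$ with $\sqrt N\tau_N\to\infty$. KS project $\hat\pi$ on the tightened cone $\C+\tau_N\bar a$, add a normal vector $Z^*$ with the estimated covariance of $\hat\pi$, and measure the distance back to the tightened cone. Equivalently, their test rejects if $D$ exceeds the conditional $1-\alpha$ quantile of
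\begin{equation}\label{eq:ks}
d\big(\Pi_\C(\hat\pi-\tau_N\bar a)+Z^*\big).
\end{equation}
Their Theorem 4.2 asserts that for diagonal $\Omega$ and $\alpha\le1/2$,
\begin{equation}\label{eq:claim}
\liminf_{N\to\infty}\ \inf_{\pi\in\mathcal P\cap\C}\Pr\{\text{accept}\}=1-\alpha .
\end{equation}
The class $\mathcal P$ is defined by their Condition S.1. Describe $\C$ by inequalities $b'x\le0$, and let $g$ be $b'$ times the vector of choice indicators of one independent consumer per budget. For each inequality other than nonnegativity and adding up, the condition requires $\mathrm{var}(g)>0$ and $\E|g/\sqrt{\mathrm{var}(g)}|^{2+c_1}<c_2$.

\subsection{A Geometric Characterization}
For $\pi\in\C$, let $\T=\C+\R\pi$ be the tangent cone, $d_\T$ the distance to it, and $\Lin=\T\cap(-\T)$. Since $\C$ is polyhedral, there is $\delta>0$ such that $\pi+x\in\C$ whenever $x\in\T$ and $\|x\|\le\delta$. Hence $\Pi_\C(\pi+z)=\pi+\Pi_\T z$ for $\|z\|\le\delta$, and for $\lambda\ge0$,
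\begin{equation}\label{eq:local}
d(\lambda\pi+z)\ge d_\T(z),\quad\text{with equality if }\|z\|\le\lambda\delta .
\end{equation}
Call $\pi$ a \emph{nondegenerate boundary point} if $\Pr\{\zeta\notin\T\}>0$. This probability is then at least $1/2$, because $\T$ is a finite intersection of half spaces. Also, $d_\T(\zeta)$ then has a positive density on $(0,\infty)$, because $d_\T$ is positively homogeneous.

Let $V$ be the space of vectors whose $J$ blocks have equal sums, and let $V_0\subset V$ be the subspace on which these sums vanish.

\begin{thm}\label{thm:iff}
Let Assumption \ref{ass} hold and $0<\alpha<1/2$. Suppose that $\C$ spans $V$ and that $\pi$ is a strictly positive probability vector on the boundary of $\C$ relative to $V$. Let $a=\bar a-\Pi_\Lin\bar a$. If
\begin{equation}\label{eq:acute}
\langle a,x\rangle>0\quad\text{for every }x\in\T\setminus\Lin,
\end{equation}
then the rejection probability of cone tightening at $\pi$ converges to $\alpha$. Otherwise its limit inferior is strictly greater than $\alpha$.
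\end{thm}

The proof of KS rests on the claim that constraints binding at $\pi$ still bind at the tightened projection. But tightening moves different constraints by different amounts. If two of them are nearly parallel, restoring the one that moved more leaves the other with slack of order $\tau_N$, and the simulation then ignores it. The next lemma makes this precise.

Let $b_k'x\le0$, $k=0,\dots,m$, with $m\geq1$, be the inequalities that describe $\T$ within $V$. Define $\beta_k\in V$ by $\langle\beta_k,x\rangle=b_k'x$ for all $x\in V$. Put $Q_{kl}=\langle\beta_k,\beta_l\rangle$ and $\phi_k=-b_k'\bar a>0$. Let $\Phi$ be the standard normal c.d.f.\ and $z_p=\Phi^{-1}(p)$.

\begin{lem}\label{lem:drop}
In the setting of Theorem \ref{thm:iff}, suppose $\phi_kQ_{00}<\phi_0Q_{0k}$ for $k=1,\dots,m$. Then \eqref{eq:acute} fails, and the limit inferior of the rejection probability is at least
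\[
\Pr\Big\{\max_{0\le k\le m}b_k'\zeta/\sqrt{Q_{kk}}>z_{1-\alpha}\sqrt{b_0'\Sigma b_0/Q_{00}}\Big\}.
\]
\end{lem}

\subsection{Examples}
\begin{example}
Take Example 3.2 of KS, which has three budgets with four patches each and 25 types. Its five economic constraints are listed in their Section 4.3. For each pair of budgets, the probabilities of choosing below the other budget sum to at most one. The three probabilities of choosing below both other budgets sum to at most one. The three probabilities of choosing above both sum to at least one. On $V$, replace ``one'' by the common block sum.

Let $b_0$ be the ``below both'' constraint and $b_1$ the constraint for budgets 1 and 2. Let $\pi$ be the average of the eight types at which both bind. Then $\pi>0$ and the other three constraints are slack. Each block of $\bar a$ is $(3,5,5,12)/25$, ordered from ``below both'' to ``above both,'' so $\phi_0=16/25$ and $\phi_1=9/25$. Let $\Omega$ be diagonal, with weight 1 on the first two budgets and 4 on the third. The orthogonal decomposition $V=V_0\oplus\R\mathbf 1_{12}$ gives
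\[
Q_{00}=\tfrac34\big(1+1+\tfrac14\big)+\tfrac1{24}=\tfrac{83}{48},\qquad Q_{01}=\tfrac12+\tfrac12=1 .
\]
Since $9\cdot83/48<16$, cone tightening overrejects at $\pi$.
\end{example}

The failure can be as severe as possible, even with identity weighting.

\begin{thm}\label{thm:one}
Let $0<\alpha<1/2$ and $\varepsilon>0$. There are finitely many linear budgets for two goods and a strictly positive probability vector $\pi\in\C$, satisfying Condition S.1 with $(c_1,c_2)=(1,28)$, for which the following holds. With $\Omega$ the identity, equal sample sizes, and any admissible $\tau_N$, cone tightening has $\liminf_N\Pr\{\text{reject}\}\ge1-\varepsilon$ at $\pi$.
\end{thm}

The error is toward rejection. It gives no reason to doubt the empirical finding of KS, which is a failure to reject.

\section{Statistical Testing}

From here on, $\C$ may be any nonempty closed convex cone in $\R^I$ unless stated otherwise.

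\subsection{Simulating a Critical Value}
We need a particular way to generate a normal vector with multinomial covariance. Given a distribution $p$ on $m$ cells, add empty cells until there are $2^L$, where $L=\lceil\log_2m\rceil$. Place the cells at the leaves of a complete binary tree. An internal node $v$ has children $v0$ and $v1$, mass $p_v$, and splitting ratio $q_v=p_{v0}/p_v$, with $0/0=0$. Given a number $G_v$ for each internal node, set $W_{\rm root}=0$ and
\[
W_{v0}=q_vW_v+\sqrt{p_vq_v(1-q_v)}\,G_v,\qquad W_{v1}=W_v-W_{v0}.
\]
Let $W(p,G)$ collect the values at the $m$ original leaves. For independent standard normal $G_v$, it has law $N(0,\mathrm{diag}(p)-pp')$; see the proof of Lemma \ref{lem:couple}. Also define
\[
\gamma_v^2=1-\log\big(2\Phi(-|G_v|)\big),\qquad
M(G)=\sum_{\ell=0}^{L-1}\Big(\sum_{v\text{ at depth }\ell}\gamma_v^4\Big)^{1/4}.
\]

Fix any $\kappa>0$; the choice $\kappa=1$ will do. One replication consists of three steps.
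\begin{itemize}
\item[(i)] Independently for each budget with $I_j\le N_j$, draw a standard normal vector $G$ and set $Z_j^*=W(\hat\pi_j,G)/\sqrt{N_j}$ and $h_j=M(G)^2/N_j$. For a budget with $I_j>N_j$, draw a standard exponential $E$ and set $Z_j^*=0$ and $h_j=(1+\sqrt E)/\sqrt{N_j}$.
\item[(ii)] Stack the $Z^*_j$ into $Z^*$ and set $\Delta=4(\omega\sum_jh_j^2)^{1/2}$.
\item[(iii)] Compute
\begin{equation}\label{eq:star}
D^*=\min_{0\le\lambda\le1}\Big\{d(\lambda\hat\pi+Z^*)+\frac{\kappa\lambda^2}2\Big\}+\Delta+\frac{(\|Z^*\|+\Delta)^2}{\kappa}.
\end{equation}
\end{itemize}
Let $\hat c_{1-\alpha}$ be the $1-\alpha$ quantile of $D^*$ given the data. The test rejects if $D>\hat c_{1-\alpha}$. With $R$ replications one uses the p-value
\[
\hat p=\frac{1+\#\{r\le R:D_r^*\ge D\}}{R+1}.
\]
For $\C=\{A\nu:\nu\ge0\}$, step (iii) is a second-order cone program in $(\lambda,\nu)$, so no facets are needed.

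\subsection{Discussion}
If $\pi$ were known, one could compare $D$ with $d(\pi+Z_r)$ for independent copies $Z_r$ of $\hat\pi-\pi$. Using $\hat\pi$ in place of $\pi$ causes an error. We bound it by a term that depends on the replication plus a term that depends on the actual sampling error. The second term is unobserved. However, it suffices to charge each replication for \emph{its own} version of that term, because the sample and the replications are then ranked by one common score. The next lemma provides the required bound. Let $U$ denote the random numbers drawn in step (i), and note that $\Delta$ depends on $U$ alone.

\begin{lem}\label{lem:couple}
For every probability vector $\pi$ there are i.i.d.\ pairs $(Z_r,U_r)$, $r=0,1,\dots$, with $Z_r$ distributed as $\hat\pi-\pi$ and $U_r$ as $U$, that have the following property. Put $\hat\pi=\pi+Z_0$, and compute $Z_r^*$ and $\Delta_r$ from $(\hat\pi,U_r)$. Then almost surely
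\[
\|Z_r-Z_r^*\|\le(3\Delta_r+\Delta_0)/4,\qquad r\ge1 .
\]
\end{lem}

In fixed dimension $\Delta$ is of order $1/N$, like a continuity correction. Some correction is needed if Condition S.1 is to be dropped. To see this, take two crossing budgets and identity weighting, so that the null is $\pi_{1|1}\le\pi_{2|2}$ in the notation of KS. Let both probabilities equal $t/N_1$. The two counts $X,Y$ converge to independent Poisson variables with means $t$ and $t\rho_2/\rho_1$. If $Y=0$, then $D\ge X/(\sqrt2N_1)$, while the $1-\alpha$ quantile of $\|Z^*\|$ is at most $z_{1-\alpha/2}\sqrt{2X}/N_1$. Any critical value bounded by this quantile, including that of KS, therefore rejects if $Y=0$ and $X>4z^2_{1-\alpha/2}$. The limiting probability of this event is near one when $t$ is large and $t\rho_2/\rho_1$ is small.

\subsection{Theoretical Justification}

\begin{thm}\label{thm:exact}
For all $J$, $I_j$ and $N_j$, every closed convex cone $\C$, every positive definite $\Omega$, every $\kappa>0$, $R\ge1$ and $\alpha\in(0,1)$, and every probability vector $\pi\in\C$,
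\[
\Pr\{D>\hat c_{1-\alpha}\}\le\alpha\qquad\text{and}\qquad\Pr\{\hat p\le\alpha\}\le\alpha .
\]
\end{thm}

Exactness has no first-order cost.

\begin{thm}\label{thm:rate}
Fix a polyhedral $\C$, a matrix $\Omega$, a nondegenerate boundary point $\pi$, and $0<\alpha<1/2$. Let Assumption \ref{ass} hold, and let $\epsilon_N=(\kappa_N+1/\kappa_N)/\sqrt N\to0$.
\begin{itemize}
\item[(i)] There is a constant $K$ such that, at $\pi$ and for all large $N$,
\[
\alpha-K\epsilon_N\le\Pr\{D>\hat c_{1-\alpha}\}\le\alpha .
\]
For $\kappa=1$ the gap is $O(N^{-1/2})$.
\item[(ii)] Let $t$ be in the column space of $\Sigma$, which is $V_0$ if $\pi>0$. At $\pi+t/\sqrt N$, the rejection probability converges to $\Pr\{d_\T(t+\zeta)>c\}$, where $c$ is the $1-\alpha$ quantile of $d_\T(\zeta)$.
\end{itemize}
\end{thm}

Suppose a polyhedral $\C$ contains some strictly positive probability vector but not every probability vector. The segment from the former to an excluded one leaves $\C$ at a strictly positive, nondegenerate boundary point. For $\alpha\le1/2$ the two theorems then give
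\[
\inf_{\pi\in\C}\Pr\{D\le\hat c_{1-\alpha}\}\ge1-\alpha\ \text{ for every }N,\qquad
\lim_{N\to\infty}\inf_{\pi\in\C}\Pr\{D\le\hat c_{1-\alpha}\}=1-\alpha ,
\]
where the case $\alpha=1/2$ follows by monotonicity. This is the strengthening of \eqref{eq:claim} announced in the introduction.

\section{Methods for Many Patches}

Theorem \ref{thm:exact} settles size in every dimension, so we turn to power. For $\lambda\in[0,1]$, let $c_{\lambda,\pi}(\alpha)$ be the $1-\alpha$ quantile of $d(\lambda\pi+Z)$, where $Z$ has the true law of $\hat\pi-\pi$. Our benchmark is the oracle that rejects if $D>c_{\lambda,\pi}(\alpha)$. It knows the law of the sampling error and uses a fraction $\lambda$ of the true slack of every constraint. It has level $\alpha$ because of the inequality of Fang and Seo (2021),
\begin{equation}\label{eq:shrink}
d(\pi+z)\le d(\lambda\pi+z)\qquad(\pi\in\C,\ 0\le\lambda\le1),
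\end{equation}
which holds since $\C+(1-\lambda)\pi\subset\C$. Define
\[
\sigma_N^2=\omega\sum_j\frac1{N_j},\qquad e_N^2=\omega\sum_j\frac{\min(I_j,N_j)}{N_j^2}\le\sigma_N^2 .
\]

\begin{thm}\label{thm:oracle}
There is a universal constant $K$ such that, for all $\C$, $\Omega$, $\kappa$ and sample sizes, every probability vector $\pi$, every $\lambda\in[0,1]$ and $0<u<\alpha$,
\[
\Pr\{D>\hat c_{1-\alpha}\}\ge\Pr\Big\{D>c_{\lambda,\pi}(\alpha-u)+\kappa\lambda^2+\frac K{u^2}\Big(e_N+\frac{\sigma_N^2}\kappa\Big)\Big\}-u .
\]
\end{thm}

Take $\lambda=0$ and $\kappa\ge\sigma_N$. Since $\E\|Z\|^2\le\sigma_N^2$, power tends to one whenever $d(\pi)/\sigma_N\to\infty$, regardless of $I$ and $H$. Next let $\lambda_N\downarrow0$ arbitrarily slowly, set $\kappa=\sigma_N/\lambda_N$, and let $u\to0$ slowly enough. The excess over the oracle's critical value is then $o(\sigma_N)$ provided that $\max_jI_j/N_j\to0$.

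The last restriction reflects the use of a normal approximation in all cells. It can be removed.

\begin{thm}\label{thm:all}
Let Assumption \ref{ass} hold, and fix $\alpha\in(0,1)$ and $\lambda_N\to0$ in $[0,1]$. There is a sequence $u_N\to0$ with the following property. For every $N$, all $I_1,\dots,I_J$, every closed convex cone $\C$ and every $\Omega$ with $\omega\le1$, there is a critical value $\tilde c$, computed from the data, such that $\Pr\{D>\tilde c\}\le\alpha$ at every probability vector in $\C$ and
\[
\Pr\{D>\tilde c\}\ge\Pr\big\{D>c_{\lambda_N,\pi}(\alpha-u_N)+u_N/\sqrt N\big\}-u_N
\]
at every probability vector $\pi$. Here $c_{\lambda,\pi}$ is read as $+\infty$ at nonpositive arguments.
\end{thm}

The construction simulates only a few frequent patches. The noise in the rare patches need not be simulated, because its effect on the distance is nearly deterministic. That effect is estimated from a small held-out sample, along a short list of directions.

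\section{Conclusion}

Stochastic rationalizability can be tested exactly, in any dimension, from the generators of the cone alone. Three issues remain.

\smallskip\noindent\textbf{(1)} The constants in Lemma \ref{lem:couple} are not optimized, and we report no simulations. With three budgets of four patches, identity weighting and $N_j=1000$, a typical $\Delta$ is roughly $0.07$. The test will be markedly conservative at such sample sizes.

\smallskip\noindent\textbf{(2)} Theorem \ref{thm:all} is an existence result with no useful rate. Both it and Theorem \ref{thm:oracle} compare critical values at the scale $N^{-1/2}$. When all patches are rare, $D$ fluctuates on a smaller scale, and we make no claim at that scale.

\smallskip\noindent\textbf{(3)} We do not treat the smoothed and endogeneity-corrected estimators in Section 5 of KS. The proofs given there rely on the step refuted in Section 3.

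\begin{thebibliography}{99}
\bibitem{} Bai, Y., K. Ponomarev, A. Santos, A. M. Shaikh, M. Tabord-Meehan, and A. Torgovitsky (2026): ``Inference for Linear Systems with Unknown Coefficients,'' arXiv:2604.24904.
\bibitem{} Berger, R. L., and D. D. Boos (1994): ``P Values Maximized Over a Confidence Set for the Nuisance Parameter,'' \emph{Journal of the American Statistical Association}, 89.
\bibitem{} Cox, G., and X. Shi (2023): ``Simple Adaptive Size-Exact Testing for Full-Vector and Subvector Inference in Moment Inequality Models,'' \emph{Review of Economic Studies}, 90.
\bibitem{} Derumigny, A., L. Girard, and Y. Guyonvarch (2025): ``Can We Have It All? Non-Asymptotically Valid and Asymptotically Exact Confidence Intervals for Expectations and Linear Regressions,'' arXiv:2507.16776.
\bibitem{} Dufour, J.-M. (2006): ``Monte Carlo Tests with Nuisance Parameters,'' \emph{Journal of Econometrics}, 133.
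\bibitem{} Fang, Z., A. Santos, A. M. Shaikh, and A. Torgovitsky (2023): ``Inference for Large-Scale Linear Systems with Known Coefficients,'' \emph{Econometrica}, 91; arXiv:2009.08568.
\bibitem{} Fang, Z., and J. Seo (2021): ``A Projection Framework for Testing Shape Restrictions That Form Convex Cones,'' \emph{Econometrica}, 89; arXiv:1910.07689.
\bibitem{} Hoderlein, S., and J. Stoye (2015): ``Testing Stochastic Rationality and Predicting Stochastic Demand: The Case of Two Goods,'' \emph{Economic Theory Bulletin}, 3.
\bibitem{} Hong, H., and J. Li (2018): ``The Numerical Delta Method,'' \emph{Journal of Econometrics}, 206.
\bibitem{} Kitamura, Y., and J. Stoye (2018): ``Nonparametric Analysis of Random Utility Models,'' \emph{Econometrica}, 86, 1883--1909; arXiv:1606.04819.
\bibitem{} Koml\'os, J., P. Major, and G. Tusn\'ady (1975): ``An Approximation of Partial Sums of Independent RV's, and the Sample DF. I,'' \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und Verwandte Gebiete}, 32.
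\bibitem{} Li, L., and M. Henry (2022): ``Finite Sample Inference in Incomplete Models,'' arXiv:2204.00473.
\bibitem{} McDiarmid, C. (1989): ``On the Method of Bounded Differences,'' in \emph{Surveys in Combinatorics}.
\bibitem{} McFadden, D., and M. K. Richter (1991): ``Stochastic Rationality and Revealed Stochastic Preference,'' in \emph{Preferences, Uncertainty, and Optimality}.
\bibitem{} Rose, H. (1958): ``Consistency of Preference: The Two-Commodity Case,'' \emph{Review of Economic Studies}, 25.
\bibitem{} Romano, J. P., and M. Wolf (2000): ``Finite Sample Nonparametric Inference and Large Sample Efficiency,'' \emph{Annals of Statistics}, 28.
\bibitem{} Talagrand, M. (1996): ``New Concentration Inequalities in Product Spaces,'' \emph{Inventiones Mathematicae}, 126.
\bibitem{} Zubkov, A. M., and A. A. Serov (2013): ``A Complete Proof of Universal Inequalities for the Distribution Function of the Binomial Law,'' \emph{Theory of Probability and Its Applications}, 57.
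\end{thebibliography}

\appendix
\section{Proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:iff}}]
Since $\pi>0$, $\zeta$ has a positive density on $V_0$. As $V=V_0\oplus\R\pi$, every nonempty open subset of $V$ that is invariant under translation along $\pi$ has positive probability. In particular $\pi$ is nondegenerate. Also $a\neq0$, because $\bar a$ is interior to $\T\ne V$.

For $y\in V$, let $c(y)$ be the $1-\alpha$ quantile of $d_\T(y+\zeta)$. The function $c$ is 1-Lipschitz, $c(y+x)\le c(y)$ for $x\in\T$, and $c(0)>0$. Moreover,
\begin{equation}\label{eq:strict}
c(x)<c(0)\quad\text{for }x\in\T\setminus\Lin .
\end{equation}
Indeed, $d_\T(-x)>0$, and at $z=-ux$ we have $d_\T(z)=u\,d_\T(-x)$ and $d_\T(x+z)=(u-1)_+d_\T(-x)$. For suitable $u>0$ this gives $d_\T(x+z)<c(0)<d_\T(z)$, an open condition on $z$. Since $d_\T(x+\cdot)\le d_\T$, we get $\Pr\{d_\T(x+\zeta)<c(0)\}>1-\alpha$, which proves \eqref{eq:strict}.

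Put $\zeta_N=\sqrt N(\hat\pi-\pi)$, $t_N=\sqrt N\tau_N$, and $y_N=\Pi_\T(\zeta_N-t_Na)$. Translations by $\Lin$ commute with $\Pi_\T$ and leave $d_\T$ unchanged. Thus, with probability tending to one, $\sqrt ND=d_\T(\zeta_N)$ and $\sqrt N$ times \eqref{eq:ks} equals $d_\T(y_N+\sqrt NZ^*)$. For fixed $y$, the c.d.f.\ of $d_\T(y+\zeta)$ is strictly increasing on $[0,\infty)$. So conditional quantiles of $d_\T(y+\sqrt NZ^*)$ at levels $1-\alpha+o_p(1)$ converge in probability to $c(y)$. By the Lipschitz property, the convergence is locally uniform in $y$. There are three cases.

\emph{Case 1: \eqref{eq:acute} holds.} By compactness, $\langle a,x\rangle\ge k\|x\|$ on $\T\cap\Lin^\perp$ for some $k>0$. Once $\|\zeta_N\|\le kt_N$, we have $\langle\zeta_N-t_Na,x\rangle\le0$ on that cone, and so $y_N\in\Lin$. The scaled critical value converges to $c(0)$, and the rejection probability converges to $\alpha$.

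\emph{Case 2: $\langle a,x\rangle<0$ for some $x\in\T$.} Then $x_0=\Pi_\T(-a)$ satisfies $\langle a,x_0\rangle=-\|x_0\|^2<0$, so $x_0\notin\Lin$. Also $y_N/t_N\to_px_0$. Fix $u>0$. If a defining inequality $b'x\le0$ of $\T$ binds at $x_0$, then $b'(y_N-ux_0)\le0$. If it does not, then $b'y_N\to_p-\infty$. Hence $y_N-ux_0\in\T$ with probability tending to one, and then $d_\T(y_N+\cdot)\le d_\T(ux_0+\cdot)$. By \eqref{eq:strict},
\begin{equation}\label{eq:case2}
\liminf_N\Pr\{\text{reject}\}\ge\Pr\{d_\T(\zeta)>c(ux_0)\}>\alpha .
\end{equation}

\emph{Case 3: $\langle a,\cdot\rangle\ge0$ on $\T$, with equality at some $x_1\in\T\setminus\Lin$.} Let $\T_0=\{x\in\T:\langle a,x\rangle=0\}$. The point $\Pi_\T(z-ta)$ minimizes $\|x-z\|^2/2+t\langle a,x\rangle$ over $\T$, so it converges to $\Pi_{\T_0}z$ as $t\to\infty$. The convergence is locally uniform because projections are 1-Lipschitz. Hence the limit inferior is at least $\Pr\{d_\T(\zeta)>c(\Pi_{\T_0}\zeta)\}$. This event contains $\{d_\T(\zeta)>c(0)\}$, which has probability $\alpha$. Now take $z=x_1-ua/\|a\|$ with $c(x_1)<u<c(0)$. Then $\Pi_{\T_0}z=x_1$ and $d_\T(z)=u$. So the open set $\{z:c(\Pi_{\T_0}z)<d_\T(z)<c(0)\}$ is nonempty, and it adds positive probability.
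\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:drop}}]
The projection of $-a$ on $\{x\in V:b_0'x\le0\}$ is $x_0=-a-(\phi_0/Q_{00})\beta_0$. It satisfies $b_0'x_0=0$ and $b_k'x_0=\phi_k-\phi_0Q_{0k}/Q_{00}<0$ for $k\ge1$. Hence $x_0=\Pi_\T(-a)\neq0$, and Case 2 applies. For each $z\in V$ and all large $u$, $d_\T(ux_0+z)=(b_0'z)_+/\sqrt{Q_{00}}$. Let $u\to\infty$ in \eqref{eq:case2} and use $d_\T(\zeta)\ge b_k'\zeta/\sqrt{Q_{kk}}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:one}}]
\emph{Budgets.} Fix integers $1\le m\le n$. Index the ray through $(1-s,s)$, $s\in[0,1]$, by $x=(n+1)(2s-1)$. Take $J=2n+3$ budgets labeled $\ast$, $\dagger$ and $k=-n,\dots,n$, and put
\[
f_\ast(x)=0,\qquad f_k(x)=k-x,\qquad f_\dagger(x)=-x+\frac{x+1}{n+3}.
\]
Expenditure is one, and prices are defined by $p_j'(1-s,s)'=2n+3-f_j(x)$. They are positive. The point of budget $j$ on ray $x$ lies below budget $i$ if and only if $f_j(x)<f_i(x)$. The only crossings are those of $\ast$ with $k$ at $x=k$, of $\ast$ with $\dagger$ at $e=1/(n+2)$, and of $0$ with $\dagger$ at $-1$. Writing $x_j$ for the ray chosen from budget $j$, the Weak Axiom therefore says
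\begin{equation}\label{eq:warp}
x_k>k\Rightarrow x_\ast>k,\qquad x_\dagger>e\Rightarrow x_\ast>e,\qquad x_0>-1\Rightarrow x_\dagger>-1 .
\end{equation}
With two goods, the Weak Axiom implies the Strong Axiom (Rose, 1958). It follows that a probability vector is rationalizable if and only if each premise in \eqref{eq:warp} is at most as likely as its conclusion. For sufficiency, generate all $x_j$ as quantiles of one uniform variable, as in Hoderlein and Stoye (2015). These inequalities and nonnegativity describe $\C$ within $V$. They can all hold strictly, so $\C$ spans $V$. Let $b_k'\pi=\Pr\{x_k>k\}-\Pr\{x_\ast>k\}$.

\emph{The population.} On budget $\ast$, which has $2n+3$ patches, spread mass $1/2$ evenly and add $1/4$ to each end patch. Then $P_k=\Pr\{x_\ast>k\}\in[1/4,3/4]$ and $P_0\le0.55$. Let $\Pr\{x_k>k\}$ equal $P_k$ for $0\le k\le m$ and $1/8$ for all other $k$. On budget $0$, give the two remaining patches equal mass. On budget $\dagger$, use masses $(1/8,3/4,1/8)$ in increasing order of $x$. Then $\pi>0$, the constraints $b_0,\dots,b_m$ bind, and all others are slack. Each $g$ in Condition S.1 has $|g|\le1$ and variance at least $7/64$, and $(64/7)^{3/2}<28$.

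\emph{Tightening.} The number $\phi_k$ is the share of types with $x_k<k<x_\ast$. For $k\ne0$, budget $k$ has two patches, and both are allowed when $x_\ast>k$. So $\phi_k\le1/2$. When $x_\ast>1$, seven pairs of patches are allowed on budgets $0$ and $\dagger$, and five of them have $x_0<0$. Each of the $n+3$ patches with $x_\ast<1$ occurs in at most $7\cdot2^n$ types, whereas the last patch occurs in $7\cdot2^{2n}$ types. Hence $\phi_0\to5/7$ as $n\to\infty$.

Let $u$ be the probability vector that is uniform on each budget, so that $V=V_0\oplus\R u$ orthogonally. Then $Q_{kl}$ is the inner product of the blockwise centered vectors $b_k$ and $b_l$, plus $(b_k'u)(b_l'u)/|u|^2$. Fix $m$ and let $0\le k,l\le m$. Budget $\ast$ has $n_k=n+O(1)$ patches to the right of $k$. It contributes
\[
\min(n_k,n_l)-\frac{n_kn_l}{2n+3}=\frac n2+O(1).
\]
The other contributions are bounded, since $|b_k'u|\le1\le|u|$. Thus $Q_{kl}/Q_{00}\to1$. As $5/7>1/2$, Lemma \ref{lem:drop} applies for all large $n$.

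\emph{The limit.} As $n\to\infty$, $4b_k'\Sigma b_l/J\to1+1\{k=l\}$. The bound in Lemma \ref{lem:drop} therefore tends to $\Pr\{\max_{0\le k\le m}\xi_k-\xi>\sqrt2z_{1-\alpha}\}$, where $\xi,\xi_0,\dots,\xi_m$ are independent standard normals. This tends to one as $m\to\infty$. Choose $m$, and then $n$, large enough.
\end{proof}

The coupling rests on the following Tusn\'ady-type lemma. Write $u(q)=(\sqrt q,\sqrt{1-q})$.

\begin{lem}\label{lem:bin}
Let $B$ be the c.d.f.\ of the binomial law with parameters $n\ge0$ and $q\in[0,1]$. For real $g$, let $Y=\min\{y\in\{0,\dots,n\}:B(y)\ge\Phi(g)\}$ and $\gamma^2=1-\log(2\Phi(-|g|))$. Then
\[
|g|\le\sqrt2\gamma,\qquad\big|Y-nq-\sqrt{nq(1-q)}\,g\big|\le\gamma^2,\qquad\sqrt n\,|u(Y/n)-u(q)|\le\gamma .
\]
\end{lem}

\begin{proof}
From $2\Phi(-|g|)\le e^{-g^2/2}$ we get $1+g^2/2\le\gamma^2$, and hence the first claim. The others are trivial unless $n\ge1$ and $0<q<1$. We use only $B(Y-1)\le\Phi(g)\le B(Y)$, which is preserved by the symmetry $(Y,q,g)\mapsto(n-Y,1-q,-g)$. For $y\in[0,n]$ let
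\[
k(y)=y\log\frac y{nq}+(n-y)\log\frac{n-y}{n-nq},\qquad r(y)=\mathrm{sgn}(y-nq)\sqrt{2k(y)} .
\]

For the third claim, assume by symmetry that $Y\le nq$. Chernoff's bound gives $\Phi(-|g|)\le B(Y)\le e^{-k(Y)}$, so $k(Y)\le\gamma^2$. Relative entropy dominates squared Hellinger distance, so $n|u(Y/n)-u(q)|^2\le k(Y)$.

For the second claim, put $\sigma^2=nq(1-q)$ and $f(r)=\sigma r+r^2/2$. We first show that
\begin{equation}\label{eq:root}
y-nq\le f(r(y)),\qquad y\in[0,n].
\end{equation}
Write $x=|y-nq|$ and $r=r(y)$. The function $1/k''(y)=y(n-y)/n$ is 1-Lipschitz and equals $\sigma^2$ at $nq$. If $y\ge nq$, Taylor's formula and Jensen's inequality give
\[
\frac{r^2}2\ge\int_0^x\frac{x-t}{\sigma^2+t}\,dt\ge\frac{x^2}{2(\sigma^2+x/3)},
\]
so $x\le\sigma r+r^2/3$. If $y<nq$, Taylor's formula gives $r^2(\sigma^2-x)\le x^2$, so $\sigma|r|\le x+r^2/2$. This proves \eqref{eq:root}.

Zubkov and Serov (2013) prove that $\Phi(r(y))\le B(y)$ for integers $1\le y<n$. The inequality also holds at $y=0$, since $B(0)=e^{-r(0)^2/2}$. We deduce that $Y-1-nq\le f(g)$. If $Y=0$, use $-nq\le-\sigma^2/2=\min f$. If $Y\ge1$, then $r(Y-1)\le g$. Either $g=r(y)$ for some $y\ge Y-1$, and \eqref{eq:root} applies; or $g>r(n)>0$, and $n-nq\le f(r(n))\le f(g)$. Thus $Y-nq-\sigma g\le1+g^2/2$. Symmetry gives the lower bound.
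\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:couple}}]
We treat the budgets independently and show for each that
\begin{equation}\label{eq:block}
|Z_{r,j}-Z^*_{r,j}|\le3h_{r,j}+h_{0,j}.
\end{equation}
The lemma then follows from $\|\cdot\|\le\sqrt\omega\,|\cdot|$ and the triangle inequality in $\R^J$. Write $n=N_j$ and $p=\pi_j$.

Suppose $I_j>n$. We have $\E|\hat\pi_j-p|\le n^{-1/2}$, and one observation changes $|\hat\pi_j-p|$ by at most $\sqrt2/n$. The bounded differences inequality (McDiarmid, 1989) gives $\Pr\{\sqrt n|\hat\pi_j-p|>1+t\}\le e^{-t^2}$. So $Z_{r,j}$ can be coupled with the exponential draw such that $|Z_{r,j}|\le h_{r,j}$, which gives \eqref{eq:block}.

Now suppose $I_j\le n$. Given $G$, set $Y_{\rm root}=n$. Let $Y_{v0}$ be the count of Lemma \ref{lem:bin} with parameters $(Y_v,q_v,G_v)$, and let $Y_{v1}=Y_v-Y_{v0}$. For standard normal $G$, the vector $Y(G)$ of leaf counts is multinomial with parameters $(n,p)$. Define $Z_{r,j}=Y(G_r)/n-p$, where $G_r$ is the draw for budget $j$ in $U_r$.

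Let $|x|_{b,\ell}$ be the $\ell_b$ norm of $(x_v)$ over the nodes at depth $\ell$. Suppose $x_{\rm root}=0$ and $(x_{v0},x_{v1})=x_vw_v+y_v$, where $w_v,y_v\in\R^2$, $|w_v|\le1$ and $|y_v|\le t_v$. For $b\in\{2,4\}$, Minkowski's inequality gives
\begin{equation}\label{eq:prop}
|x|_{b,\ell}\le\sum_{i<\ell}|t|_{b,i}.
\end{equation}
We apply this four times. Put $\mu_v=np_v$, $s_v=\sqrt{q_v(1-q_v)}\le1/2$, $g_\ell=|\gamma|_{4,\ell}$, $M_\ell=\sum_{i<\ell}g_i$ and $M=M_L$. Hats denote quantities computed from $\hat p=Y(G)/n$.

\emph{Step 1.} Let $a_v=\sqrt{Y_v}-\sqrt{\mu_v}$. Then $(a_{v0},a_{v1})=a_vu(q_v)+\sqrt{Y_v}\,(u(\hat q_v)-u(q_v))$. By Lemma \ref{lem:bin} and \eqref{eq:prop}, $|a|_{4,\ell}\le M_\ell$.

\emph{Step 2.} We have $W_v=\sqrt{p_v}\,\xi_v$, where $\xi_{\rm root}=0$ and
\[
(\xi_{v0},\xi_{v1})=\xi_vu(q_v)+G_v\big(\sqrt{1-q_v},-\sqrt{q_v}\big).
\]
So $|\xi|_{4,\ell}\le\sqrt2M_\ell$, whatever $p$ is. Each step is an orthogonal map. An independent standard normal $\xi_{\rm root}$ would make the leaves i.i.d.\ standard normal and would contribute $\sqrt{p_i}\,\xi_{\rm root}$ to leaf $i$. Removing it shows that $W(p,G)$ has covariance $\mathrm{diag}(p)-pp'$.

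\emph{Step 3.} Let $x_v=Y_v-\mu_v-\sqrt nW_v$. Then $(x_{v0},x_{v1})=x_v(q_v,1-q_v)+e_v(1,-1)$, where $e_v=Y_{v0}-q_vY_v-s_v\sqrt{\mu_v}G_v$. By Lemma \ref{lem:bin}, $|e_v|\le\gamma_v^2+|a_v|\gamma_v/\sqrt2$. By \eqref{eq:prop} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:kmt}
|Y(G)-np-\sqrt nW(p,G)|\le\sum_\ell\big(\sqrt2g_\ell^2+M_\ell g_\ell\big)\le\sqrt2M^2 .
\end{equation}

\emph{Step 4.} Let $G'$ be a second input, and let primes mark quantities computed from it. The differences $x_v=\sqrt n\,(W_v(\hat p,G')-W_v(p,G'))$ obey the same recursion as in Step 3, now with
\[
e_v=\sqrt{Y_v}\,\big[(\hat q_v-q_v)\hat\xi'_v+(\hat s_v-s_v)G_v'\big]+s_va_vG_v' .
\]
Write $q_v=\cos^2\theta$ and $\hat q_v=\cos^2\hat\theta$ with angles in $[0,\pi/2]$. Then
\[
|(\hat q_v-q_v,\hat s_v-s_v)|=|\sin(\hat\theta-\theta)|\le|u(\hat q_v)-u(q_v)| .
\]
Hence $|e_v|\le\gamma_v(|\hat\xi'_v|+|G_v'|)+|a_v||G_v'|/2$. By Steps 1 and 2,
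\begin{equation}\label{eq:plug}
\sqrt n\,|W(\hat p,G')-W(p,G')|\le\sum_\ell\big(2g_\ell M'_{\ell+1}+M_\ell g_\ell'\big)\le2MM' .
\end{equation}

Apply \eqref{eq:kmt} to $G_r$ and \eqref{eq:plug} to $(G,G')=(G_0,G_r)$. This gives
\[
n|Z_{r,j}-Z_{r,j}^*|\le\sqrt2M(G_r)^2+2M(G_0)M(G_r)\le3M(G_r)^2+M(G_0)^2,
\]
which is \eqref{eq:block}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:exact}}]
Use the representation of Lemma \ref{lem:couple}, and define the i.i.d.\ scores
\[
S_r=d(\pi+Z_r)+\frac{\|Z_r\|^2}{2\kappa}+\frac{\Delta_r}4+\frac{\Delta_r^2}{16\kappa},\qquad r=0,1,\dots
\]
Let $r\ge1$ and $\lambda\in[0,1]$. By \eqref{eq:shrink}, the Lipschitz property of $d$, and $\lambda\|Z_0\|\le\kappa\lambda^2/2+\|Z_0\|^2/(2\kappa)$,
\[
d(\pi+Z_r)\le d(\lambda\hat\pi+Z_r^*)+\frac{\kappa\lambda^2}2+\frac{\|Z_0\|^2}{2\kappa}+\frac{3\Delta_r+\Delta_0}4 .
\]
Lemma \ref{lem:couple} also gives
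\[
\frac{\|Z_r\|^2}{2\kappa}+\frac{\Delta_r^2}{16\kappa}\le\frac{(\|Z_r^*\|+3\Delta_r/4)^2}\kappa+\frac{\Delta_0^2+\Delta_r^2}{16\kappa}\le\frac{(\|Z_r^*\|+\Delta_r)^2}\kappa+\frac{\Delta_0^2}{16\kappa}.
\]
Add the two inequalities, add $\Delta_r/4$, and minimize over $\lambda$. Since $D=d(\pi+Z_0)$, we obtain
\[
S_r-S_0\le D_r^*-D .
\]
Hence $\hat p\ge\#\{0\le r\le R:S_r\ge S_0\}/(R+1)$. By exchangeability, the right side is at most $\alpha$ with probability at most $\alpha$. Likewise, $D>\hat c_{1-\alpha}$ implies $\Pr\{S_1\ge S_0\mid Z_0,U_0\}\le\alpha$, an event of probability at most $\alpha$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rate}}]
Below, $K$ and $k$ denote positive constants that do not depend on $N$, and $N$ is large. Let the true vector be $\pi_N=\pi+t/\sqrt N$, with $t=0$ in part (i). By \eqref{eq:local}, for $\|z\|\le\delta$,
\begin{equation}\label{eq:sand}
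\Big|\min_{0\le\lambda\le1}\Big\{d(\lambda\hat\pi+z)+\frac{\kappa\lambda^2}2\Big\}-d_\T(z)\Big|\le\frac{\kappa\|z\|^2}{\delta^2}+\frac{\|\hat\pi-\pi\|^2}{2\kappa}.
\end{equation}
Both directions use $\lambda\|\hat\pi-\pi\|\le\kappa\lambda^2/2+\|\hat\pi-\pi\|^2/(2\kappa)$. For the upper bound take $\lambda=\|z\|/\delta$.

All budgets now have $I_j\le N_j$. Stack their normal inputs into $G_r$, and let $\psi_r=1+|G_r|^2$. The usual lower bound on normal tails gives $\gamma_v^2\le K(1+G_v^2)$, so $\Delta_r\le K\psi_r/N$. Let $\Gamma_NG$ stack the vectors $\sqrt{N/N_j}\,W(\pi_{N,j},G)$, and put $f_N(G)=d_\T(\Gamma_NG)$. Each event $\{\psi_r\le\sqrt N\}$ has probability at least $1-K/\sqrt N$. When these events hold for $r=0,1$, \eqref{eq:kmt} and \eqref{eq:plug} give
\[
\|\sqrt NZ_0-\Gamma_NG_0\|\le\frac{K\psi_0}{\sqrt N},\qquad\|\sqrt NZ_1^*-\Gamma_NG_1\|\le\frac{K(\psi_0+\psi_1)}{\sqrt N}.
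\]
Also $N\|\hat\pi-\pi\|^2\le K\psi_0$ and $N(\|Z_1^*\|+\Delta_1)^2\le K\psi_1$. So \eqref{eq:sand} applies, and
\begin{equation}\label{eq:close}
|\sqrt ND_1^*-f_N(G_1)|\le K\epsilon_N(\psi_0+\psi_1).
\end{equation}

\emph{Part (ii).} As $\Gamma_NG_1$ converges in law to $\zeta$, \eqref{eq:close} gives $\sqrt N\hat c_{1-\alpha}\to_pc>0$. By \eqref{eq:local}, $\sqrt ND$ converges in law to $d_\T(t+\zeta)$. On the column space of $\Sigma$, the convex function $d_\T(t+\cdot)$ has minimum $0<c$. Its level set at $c$ is therefore null, and the claim follows.

\emph{Part (i).} Write $G=\rho\theta$, where $\rho=|G|$ has a chi density $\chi$ and is independent of the direction $\theta$. Then $f_N(G)=\rho f_N(\theta)$. The matrices $\Gamma_N$ converge and $\pi$ is nondegenerate, so $\Pr\{k\le f_N(\theta)\le K\}\ge k$. Thus $f_N(G)$ has a density on $(0,\infty)$ that is bounded below on compact sets, uniformly in $N$. Its $1-\alpha$ quantile $c_N$ converges to $c$, and
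\begin{equation}\label{eq:dens}
\Pr\{f_N(G)>c_N\}=\alpha,\qquad\Pr\{f_N(G)>c_N+\eta\}\le\alpha-k\eta\quad(0\le\eta\le1).
\end{equation}
We also claim that for all $y,\eta>0$,
\begin{equation}\label{eq:anti}
\Pr\{|f_N(G)-y|\le\eta(1+\rho^2)\}\le K\eta/y .
\end{equation}
The event $\eta(1+\rho^2)>y/2$ has probability at most $K\eta/y$. Outside it, condition on $\theta$. We may assume $f_N(\theta)>0$; put $\rho_0=y/f_N(\theta)$. The event in \eqref{eq:anti} forces $\rho_0/2\le\rho\le3\rho_0/2$ and $|\rho-\rho_0|\le\eta\rho_0(1+9\rho_0^2/4)/y$. Since $\rho_0(1+9\rho_0^2/4)\sup_{\rho\ge\rho_0/2}\chi(\rho)$ is bounded, \eqref{eq:anti} follows.

By \eqref{eq:dens} and \eqref{eq:anti}, for a large enough constant $K_1$,
\[
\Pr\{f_N(G_1)+K\epsilon_N\psi_1>c_N+K_1\epsilon_N\ \text{ or }\ \psi_1>\sqrt N\}\le\alpha .
\]
Hence, if $\psi_0\le\sqrt N$, \eqref{eq:close} gives $\sqrt N\hat c_{1-\alpha}\le c_N+K\epsilon_N\psi_0$. By \eqref{eq:local}, $\sqrt ND\ge f_N(G_0)-K\epsilon_N\psi_0$. So the test rejects whenever $\psi_0\le\sqrt N$ and $f_N(G_0)>c_N+K\epsilon_N\psi_0$. By \eqref{eq:dens} and \eqref{eq:anti}, this has probability at least $\alpha-K\epsilon_N$. The upper bound is Theorem \ref{thm:exact}.
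\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:oracle}}]
Evaluate \eqref{eq:star} at the given $\lambda$. Lemma \ref{lem:couple} gives $D_1^*\le d(\lambda\pi+Z_1)+\kappa\lambda^2+X$, where
\[
X=\frac{7\Delta_1+\Delta_0}4+\frac{\|Z_0\|^2}{2\kappa}+\frac{(\|Z_1^*\|+\Delta_1)^2}\kappa .
\]
Each $\gamma_v^2-1$ is standard exponential, so $\E\gamma_v^4=5$. By Minkowski's inequality, $(\E M^4)^{1/4}\le\sum_{\ell<L}(5\cdot2^\ell)^{1/4}\le KI_j^{1/4}$. Together with the definition of $h_j$ for $I_j>N_j$, this gives $\E\Delta^2\le Ke_N^2$. Both $\E\|Z_0\|^2$ and $\E\|Z_1^*\|^2$ are at most $\sigma_N^2$. Thus $\E X\le x:=K(e_N+\sigma_N^2/\kappa)$.

By two applications of Markov's inequality, $\Pr\{X>x/u^2\mid\hat\pi\}\le u$ with probability at least $1-u$. Since $Z_1$ is independent of $\hat\pi$, on that event $\hat c_{1-\alpha}\le c_{\lambda,\pi}(\alpha-u)+\kappa\lambda^2+x/u^2$.
\end{proof}

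The last proof uses Theorem 1.4 of Talagrand (1996). Let $X_1,X_2,\dots$ be finitely many independent variables and $Y=\sup_f\sum_nf(X_n)$, where $f$ ranges over a countable class. If $|f|\le b$ for all $f$ and $\E\sup_f\sum_nf(X_n)^2\le v$, then for a universal $K$,
\begin{equation}\label{eq:tal}
\Pr\{|Y-\E Y|\ge\varepsilon\}\le K\exp\Big\{-\frac\varepsilon{Kb}\log\Big(1+\frac{\varepsilon b}v\Big)\Big\}.
\end{equation}
If $\varepsilon b\le v$, the right side is at most $K\exp\{-\varepsilon^2/(2Kv)\}$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:all}}]
Fix $0<\varepsilon<\alpha/3$ and write $\lambda=\lambda_N$. Constants $K$ depend only on $J$ and the $\rho_j$. The threshold for ``large $N$'' never depends on $I$, $\C$, $\Omega$ or $\pi$. By duality, $d(x)=\max_{s\in\mathcal S}s'x$, where
\[
\mathcal S=\{s:s'\Omega^{-1}s\le1,\ s'\eta\le0\text{ for all }\eta\in\C\}\subset\{s:|s|\le1\}.
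\]

\emph{Step 1: construction.} We use constants $\rho$, $t\le1/4$ and $\gamma$, chosen below as functions of $\varepsilon$. Split each sample into a pilot part and a holdout part, each of size $\lfloor tN_j\rfloor$, and a main part of size $\check N_j$. Let $\tilde\pi$ and $\check\pi$ be the holdout and main frequencies.

Sort all pilot frequencies as $p_{(1)}\ge p_{(2)}\ge\cdots$, continued by zeros. Let $k$ be the least index with $kp_{(k)}\le\gamma$. The frequencies sum to $J$ and the harmonic series diverges, so $k\le k_0$ for some $k_0$ depending only on $\gamma$ and $J$. Call the first $k-1$ patches \emph{frequent} and the others \emph{rare}, and decompose vectors accordingly as $x=x^\fr+x^\ra$.

Let $\mathcal N$ be an $\varepsilon$-net of the ball of radius $2\rho$ in the frequent coordinates, with $\#\mathcal N\le(1+4\rho/\varepsilon)^k$. For $x\in\mathcal N$, choose $s_x\in\mathcal S$ attaining $d(\sqrt N\check\pi+x)$. Let $z$ be a centered normal vector with the covariance of $\sqrt N\check\pi^\fr$, estimated from the main sample. Define
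\[
\sqrt ND^\circ=\max_{x\in\mathcal N}s_x'\big[\lambda\sqrt N\check\pi+\sqrt N(\check\pi-\tilde\pi)^\ra+z\big]+9\varepsilon .
\]
Let $\tilde c$ be the $1-\alpha+2\varepsilon$ quantile of $D^\circ$ given the data.

\emph{Step 2: a coupling.} Put $\xi_0=\sqrt N(\check\pi-\pi)$. Take an independent copy of the whole sample. Let $Z_1$ be its error and $\xi_1$ its version of $\xi_0$. Given the pilot, merge the rare patches of each budget and apply Lemma \ref{lem:couple} to the main samples. There are at most $k_0+J$ merged cells. So the copy, while independent of the data, can be coupled with $z$ such that $\E|z-\xi_1^\fr|\to0$ uniformly. Also $\E|\xi_i|^2\le K$ and $\E|\xi_1-\sqrt NZ_1|^2\le Kt$. Choose $\rho$ large and $t$ small. Then for large $N$, with probability at least $1-\varepsilon^2/3$,
\begin{equation}\label{eq:good1}
|\xi_0|,|\xi_1|\le\rho,\qquad|\xi_1-\sqrt NZ_1|\le\varepsilon,\qquad\lambda|\xi_0|+|z-\xi_1^\fr|\le\varepsilon .
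\end{equation}
The pilot frequencies have mean squared Euclidean error at most $K/(tN)$. So for large $N$, with probability at least $1-\varepsilon^2/3$, every rare patch has $\pi_i\le2\gamma/k$. In Step 3 we condition on such a pilot.

\emph{Step 3: concentration.} Fix a vector $\theta$. Let $Y$ be the maximum of $s'(\theta+\xi_0^\ra)$ over those $s\in\mathcal S$ with $s'\theta\ge d(\theta)-2\rho$. If $|\xi_0|\le\rho$, then $Y=d(\theta+\xi_0^\ra)$. Let $X_n$ be the patches chosen in the main sample. Then $Y-d(\theta)=\sup_s\sum_nf_s(X_n)$, where for patch $i$ on budget $j$,
\[
f_s(i)=\frac{\sqrt N}{\check N_j}\,s_i^\ra+\frac{s'\theta-d(\theta)-\sqrt Ns'\pi^\ra}{\sum_l\check N_l}.
\]
A countable dense set of $s$ suffices. For large $N$ we have $|f_s|\le K/\sqrt N$ and
\[
\E\sup_s\sum_nf_s(X_n)^2\le K\Big(\E\max_{i\text{ rare}}\check\pi_i+|\pi^\ra|^2+\frac{\rho^2}N\Big)\le\frac{K\gamma}k .
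\]
Here we used $\E\max_{i\text{ rare}}\check\pi_i\le2\gamma/k+K/\sqrt N$, $|\pi^\ra|^2\le2J\gamma/k$, and $k\le k_0$. By \eqref{eq:tal},
\[
\Pr\{|Y-\E Y|>\varepsilon\}\le K\exp\{-k\varepsilon^2/(K\gamma)\}.
\]
The same bound holds for $\xi_1$, with the same mean.

Next, the $s_x$ are independent of the holdout sample. Apply \eqref{eq:tal} to a single function, with $b=K/(t\sqrt N)$ and $v=K\gamma/(tk)$. This gives
\[
\Pr\{\sqrt N|s_x'(\tilde\pi-\pi)^\ra|>\varepsilon\}\le K\exp\{-kt\varepsilon^2/(K\gamma)\}.
\]
Take a union bound over $x\in\mathcal N$, using $\theta=\mu\sqrt N\pi+x$ with $\mu\in\{\lambda,1\}$. The total failure probability is at most
\[
K(1+4\rho/\varepsilon)^k\exp\{-kt\varepsilon^2/(K\gamma)\}.
\]
For small enough $\gamma$, this is below $\varepsilon^2/3$ for every $k\ge1$.

\emph{Step 4: comparison.} All the above events hold together with probability at least $1-\varepsilon^2$. Work on their intersection, and put $\bar\xi=\xi_0^\ra+\xi_1^\fr$. Approximating $\xi_1^\fr$ by a point of $\mathcal N$ gives
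\begin{equation}\label{eq:good2}
|d(\mu\sqrt N\pi+\bar\xi)-d(\mu\sqrt N\pi+\xi_1)|\le4\varepsilon,\qquad\mu\in\{\lambda,1\}.
\end{equation}
Let $F=\max_xs_x'(\lambda\sqrt N\pi+\bar\xi)$. By \eqref{eq:good1} and the holdout bound, $|\sqrt ND^\circ-9\varepsilon-F|\le2\varepsilon$. Clearly $F\le d(\lambda\sqrt N\pi+\bar\xi)$.

If $\pi\in\C$, then $s_x'\pi\le0$, so $F\ge\max_xs_x'(\sqrt N\pi+\bar\xi)$. Moreover, $\sqrt N\pi+\bar\xi=\sqrt N\check\pi+(\xi_1-\xi_0)^\fr$, and $(\xi_1-\xi_0)^\fr$ is within $\varepsilon$ of $\mathcal N$. Hence $F\ge d(\sqrt N\pi+\bar\xi)-2\varepsilon$.

Combining these bounds with \eqref{eq:good1} and \eqref{eq:good2},
\begin{equation}\label{eq:final}
D^\circ\le d(\lambda\pi+Z_1)+16\varepsilon/\sqrt N,\qquad\text{and}\qquad D^\circ\ge d(\pi+Z_1)\ \text{ if }\pi\in\C .
\end{equation}

\emph{Step 5: conclusion.} With probability at least $1-\varepsilon$, the conditional probability given the data that \eqref{eq:final} fails is at most $\varepsilon$. Since $Z_1$ is independent of the data, on that event
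\[
\tilde c\le c_{\lambda,\pi}(\alpha-3\varepsilon)+16\varepsilon/\sqrt N,\qquad\text{and}\qquad\tilde c\ge c_{1,\pi}(\alpha-\varepsilon)\ \text{ if }\pi\in\C .
\]
Now $c_{1,\pi}(\alpha-\varepsilon)$ is the $1-\alpha+\varepsilon$ quantile of $D$ itself. So for all $N$ beyond some $n_0(\varepsilon)$, the test has level $\alpha$, and the power bound holds with $16\varepsilon$ in place of $u_N$. Let $\varepsilon=\varepsilon_N\to0$ so slowly that $N\ge n_0(\varepsilon_N)$ for all large $N$, and set $u_N=16\varepsilon_N$. For the finitely many remaining $N$, use the critical value of Section 4 and set $u_N=1$.
\end{proof}

\end{document}
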